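\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[round]{natbib}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dest}{\operatorname{dest}}

\title{The Eyring--Kramers law for a stochastic differential equation driven by a fractional Brownian motion}
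\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, the mean transition time of a bistable system in $\R^d$ perturbed by a small fractional noise, and we show that the normalized transition time is asymptotically exponential. The result holds for every Hurst parameter when the drift is analytic. When the optimal transition paths are nondegenerate, a smooth drift suffices and the prefactor is given by a Fredholm determinant.
\end{abstract}

\medskip
\noindent\textit{AMS classification (2020)}: 60G22, 60H10, 60F10, 60G70.

\section{Introduction}

Let $X$ be the $\R^d$-valued solution of
\begin{equation}\label{eq:sde}
X_t=x_0+\int_0^t b(X_s)\,ds+\eps\sigma B^H_t,\qquad t\ge0,
\end{equation}
where $B^H$ is a $d$-dimensional fractional Brownian motion with Hurst parameter $H\in(0,1)$, $\sigma$ is an invertible matrix and $\eps>0$ is small. The vector field $b$ has two stable equilibria $a_-$ and $a_+$, separated by a saddle $z$. The subject of this paper is the time $\tau_\eps$ that $X$ needs to pass from the first well to the second.

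For Brownian motion ($H=1/2$), the answer goes back to \citet{eyring} and \citet{kramers}. If $d=1$, $\sigma=1$ and $b=-U'$, it reads
\[
\e\tau_\eps\sim\frac{2\pi}{\sqrt{U''(a_-)|U''(z)|}}\exp\Big(\frac{2(U(z)-U(a_-))}{\eps^2}\Big).
\]
The exponential order is given by the theory of \citet{fw}, and the exponential limit law is due to \citet{day}. \citet{begk} established the prefactor for reversible diffusions in any dimension. For non-reversible diffusions see \citet{br} and \citet{leeseo}, and for a survey see \citet{berglund}. The standard proofs of the prefactor use capacities, eigenvalues or boundary value problems, and so they require the Markov property.

When $H\ne1/2$ there is no generator on $\R^d$, and the invariant law constructed by \citet{hairer} is not explicit. On bounded time intervals, large deviations and Laplace expansions are available \citep{bs,inahama}, and most probable paths have recently been studied by \citet{zjl}. \citet{ekn} bound the fluctuations around a stable state. For a linear drift the process is Gaussian and the theory of \citet{pickands} applies, but there is then no saddle. The escape problem itself has been investigated in physics by simulations and formal arguments, see \citet{sliusarenko} and \citet{barbier}. For exponentially correlated noise, \citet{lm} computed a prefactor by path integrals. To our knowledge, no analogue of the Eyring--Kramers formula has been proved for \eqref{eq:sde} for any $H\neq1/2$.

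Our aim is to prove one. For every $H\in(0,1)$ and every analytic drift satisfying the assumptions of Section~\ref{sec:model}, we obtain
\[
\e\tau_\eps\sim K\eps^{\alpha}|\log\eps|^{-m}e^{V/\eps^2},
\]
and $\tau_\eps/\e\tau_\eps$ converges to an exponential variable. Here $V$ is the minimum of a nonlocal action. If the minimizers are nondegenerate, then $\alpha=m=0$ and $K$ is given by \eqref{eq:K} below.

The starting point is the approach to concentration in the stationary regime of \citet{bkpv}, which builds on \citet{varvenne} and was extended by \citet{anps}. These authors condition on the Brownian motion of the Mandelbrot--Van Ness representation. By contraction, an innovation of age $t$ then moves the solution by $O(t^{H-3/2})$, and the whole past of age at least $t$ moves it by about $t^{H-1}$, with Gaussian tails. A bistable drift is not contractive. We therefore apply this idea to an auxiliary contractive equation and write $X$ as a deterministic function of its stationary solution. The memory can then be cut at a lag that is polynomial in $1/\eps$, with an error too small to affect the prefactor. Transitions become rare events of a finitely dependent sequence, and their probability can be computed.

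Several other classical tools are used. The sharp constant in the concentration bound comes from the inequality of \citet{borell}. The compactness argument is in the style of \citet{lions}. The outcome of an attempted transition is read on a Melnikov function, built as in \citet{palmer}. Laplace's method for Gaussian measures follows \citet{er} and \citet{benarous}. The treatment of time translation as a zero mode is familiar from the physics literature.

Section~\ref{sec:background} contains the model and the concentration bounds. The variational problem is described in Section~\ref{sec:var} and the main results are stated in Section~\ref{sec:results}. The proofs occupy Section~\ref{sec:det} (deterministic part) and Section~\ref{sec:prob} (probabilistic part).

\section{Model and probabilistic tools}\label{sec:background}

\subsection{Model}\label{sec:model}

The letters $c$ and $C$ denote positive constants that do not depend on $\eps$. The following assumptions are in force throughout.

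\medskip
\noindent$\mathbf{(H_1)}$ \textit{(confinement)} The field $b$ is $C^\infty$, grows at most polynomially, and
\[
\langle b(x)-b(x'),x-x'\rangle\le C-c|x-x'|^2,\qquad x,x'\in\R^d.
\]

\noindent$\mathbf{(H_2)}$ \textit{(two wells)} The field $b$ has exactly three zeros $a_-$, $a_+$ and $z$. The eigenvalues of $Db(a_\pm)$ have negative real parts. The matrix $Db(z)$ has one positive eigenvalue and $d-1$ eigenvalues with negative real parts. Every forward orbit of $b$ converges to a zero, and the two branches of the unstable manifold of $z$ converge to $a_-$ and $a_+$ respectively.

\medskip
\noindent$\mathbf{(H_3)}$ \textit{(ellipticity)} $\det\sigma\ne0$.

\medskip
The basic example is $b(x)=(x_1-x_1^3,-x_2,\dots,-x_d)$. We fix $x_0$ in the basin of attraction of $a_-$, and a closed ball $\cD$ of positive radius, centred at $a_+$ and contained in the basin of $a_+$. Given a dwell time $\ell\ge0$, the \emph{transition time} is
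\[
\tau_\eps=\inf\{t\ge\ell:\ X_s\in\cD\text{ for all }s\in[t-\ell,t]\}.
\]

\begin{Remark}
$\rhd$ For $\ell=0$ this is the hitting time of $\cD$. With a correlated noise, the fluctuation that carries $X$ into $\cD$ continues to act afterwards and may bring it back. The dwell time, which does not depend on $\eps$, discards such visits. Proposition~\ref{prop:adm} says which values can be used.
\end{Remark}

\subsection{Concentration in the stationary regime}

Write
\[
B^H_t=c_H\int_\R\big((t-s)_+^{H-1/2}-(-s)_+^{H-1/2}\big)dW_s,
\]
where $W$ is a two-sided Brownian motion and $c_H$ is such that $B_1^H$ is standard normal. Let $\cF_t$ be generated by the increments of $W$ before time $t$. The stationary solution of the contractive equation $dZ=-Z\,dt+\sigma\,dB^H$ is
\[
Z_t=\sigma\int_{-\infty}^t\kappa(t-s)\,dW_s,\qquad
\kappa(t)=c_H\Big(t^{H-1/2}-\int_0^te^{s-t}s^{H-1/2}ds\Big)\one_{t>0}.
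\]
Its Cameron--Martin space is $\cH=\{\sigma\kappa*h:h\in L^2(\R,\R^d)\}$, with norm $\|\sigma\kappa*h\|=\|h\|_{L^2}$ and scalar product $(\cdot,\cdot)$. Since $\hat\kappa(\lambda)=c_H\Gamma(H+\frac12)(i\lambda)^{1/2-H}/(1+i\lambda)$,
\begin{equation}\label{eq:norm}
\|v\|^2=\frac1{2\pi\Gamma(2H+1)\sin(\pi H)}\int_\R|\lambda|^{2H-1}|\sigma^{-1}\hat f(\lambda)|^2d\lambda,\qquad f=\dot v+v.
\end{equation}

Let $C_0$ be the space of continuous functions $\R\to\R^d$ that vanish at infinity. Then $C_c^\infty\subset\cH\subset C_0$ and $\|v\|_\infty\le C\|v\|$. The shifts $\theta_tv=v(t+\cdot)$ form a strongly continuous group of isometries of $\cH$. The process $Z$ takes values in the separable Banach space $\cB$ of continuous functions that are $o(|t|)$ at infinity, with norm
\[
\|w\|_*=\sup_{t\in\R}\frac{|w(t)|}{1+|t|}.
\]
Bounded subsets of $\cH$ are equicontinuous. Hence weak convergence in $\cH$ implies local uniform convergence and convergence in $\cB$.

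To cut the memory, set
\[
R=\lceil\eps^{-10/(1-H)}\rceil,\qquad \tilde Z_t=\sigma\int_{t-R}^t\kappa(t-s)\,dW_s,\qquad w_j=\eps\chi\,\theta_j\tilde Z\quad(j\in\Z),
\]
where $\chi:\R\to[0,1]$ is continuous, equals $1$ on $[-R/2,R/2]$ and vanishes outside $[-R,R]$. The sequence $(w_j)$ is stationary, and $w_j$ depends only on the increments of $W$ in $[j-2R,j+R]$.

\begin{Proposition}\label{prop:conc}
\emph{(i)} For $t\ge1$ and $r>0$, each of the variables
\[
\sup_{[0,1]}|Z|,\qquad R^{1-H}\sup_{[0,1]}|Z-\tilde Z|,\qquad t^{1-H}\sup_{s\in[t,t+1]}\big|\e[Z_s|\cF_0]\big|
\]
exceeds $r$ with probability at most $Ce^{-cr^2}$.

\emph{(ii)} Let $V>0$. For small $\eps$ there is an event $G$, with $\p(G^c)\le2e^{-V/\eps^2-1/\eps}$, on which $\|w_0-\eps Z\|_*\le\eps^4$ and, for some $v\in\cH$ with $\frac12\|v\|^2\le V+\eps$,
\[
|\eps Z-v|\le\sqrt\eps\quad\text{and}\quad|Z-\tilde Z|\le\eps^5\qquad\text{on }[-R^3,R^3].
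\]
\end{Proposition}

\section{Variational framework}\label{sec:var}

Let $w$ be a continuous function on an interval. We call $x$ a \emph{solution with input $w$} if $y=x-w$ satisfies
\begin{equation}\label{eq:ode}
\dot y=b(y+w)+w .
\end{equation}
In the sense of distributions, this means $\dot x=b(x)+\dot w+w$. In particular $X$ is a solution with input $\eps Z$. The letter $y$ always denotes a solution minus its input.

\begin{Proposition}\label{prop:dest}
For each $w\in C_0$ there is a unique solution $x[w]$ on $\R$ that tends to $a_-$ at $-\infty$. It has a limit $\dest(w)\in\{a_-,z,a_+\}$ at $+\infty$. The sets $\{\dest=a_-\}$ and $\{\dest=a_+\}$ are open in $C_0$.
\end{Proposition}

The activation energy is
\[
V=\inf\big\{\tfrac12\|v\|^2:\ v\in\cH,\ \dest(v)=z\big\}.
\]
Thus $2V$ is the infimum of \eqref{eq:norm}, with $f=\dot x-b(x)$, over paths from $a_-$ to $z$ indexed by the whole line. A minimizer $v$ is called an \emph{instanton}, and $\cM$ is the set of instantons. It is invariant under shifts.

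\begin{Proposition}\label{prop:inst}
\emph{(i)} We have $0<V<\infty$, and $\cM=\bigcup_{j\in\Z}\theta_j\cM_0$ for a nonempty compact set $\cM_0\subset\cH$.

\emph{(ii)} Let $v\in\cM$, $x=x[v]$ and $A(t)=Db(x(t))$. The equation $\dot p=-A^{\top}p$ has a unique exponentially decaying solution such that
\[
(v,\omega)=\int_\R\langle p-\dot p,\omega\rangle\,dt,\qquad\omega\in\cH.
\]
For $\omega\in v^\perp$, the linearized equation $\frac d{dt}(\zeta-\omega)=A\zeta+\omega$ has a unique bounded solution $\zeta$. The formula
\begin{equation}\label{eq:Q}
(Q_v\omega,\omega)=\int_\R\big\langle p,D^2b(x)[\zeta,\zeta]\big\rangle\,dt
\end{equation}
defines a self-adjoint trace class operator $Q_v\le I$ on $v^\perp$. The derivative $\dot v$ belongs to $\cH$ and is a nonzero element of $\cN_v=\ker(I-Q_v)$.
\end{Proposition}

We call $v$ \emph{nondegenerate} if $\cN_v=\R\dot v$. In that case $\det'(I-Q_v)>0$ denotes the Fredholm determinant of $I-Q_v$ on $\{v,\dot v\}^\perp$.

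We call the dwell time $\ell$ \emph{admissible} if no path $x[v]$ with $\frac12\|v\|^2\le V$ stays in $\cD$ during a closed time interval of length $\ell$.

\begin{Proposition}\label{prop:adm}
Every sufficiently large $\ell$ is admissible. If $H=1/2$, or if $d=1$ and $H>1/2$, every $\ell\ge0$ is admissible.
\end{Proposition}

\section{Results}\label{sec:results}

\subsection{Sharp asymptotics of the transition time}

\begin{Theorem}\label{thm:main}
Let $H\in(0,1)$, assume $\mathbf{(H_1)}$--$\mathbf{(H_3)}$ and let $\ell$ be admissible. Suppose that $b$ is real analytic, or that all instantons are nondegenerate. Then there exist $K\in(0,\infty)$, a rational $\alpha\ge0$ and an integer $m\ge0$, depending only on $b$, $\sigma$ and $H$, such that
\[
\e\tau_\eps=(1+o(1))\,K\eps^\alpha|\log\eps|^{-m}e^{V/\eps^2}\qquad\text{as }\eps\to0 .
\]
Moreover, $\tau_\eps/\e\tau_\eps$ converges in law to an exponential variable of mean $1$.
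\end{Theorem}

\subsection{The prefactor}

\begin{Theorem}\label{thm:EK}
In the setting of Theorem~\ref{thm:main}, suppose that all instantons are nondegenerate. Then up to shifts there are finitely many of them, say $v_1,\dots,v_N$. We have $\alpha=m=0$ and
\begin{equation}\label{eq:K}
\frac1K=\frac1{2\pi}\sum_{i=1}^N\frac{\|\dot v_i\|}{\sqrt{2V\det'(I-Q_{v_i})}} .
\end{equation}
\end{Theorem}

\begin{Theorem}\label{thm:open}
For fixed $b$ and $\sigma$, the set of $H$ for which all instantons are nondegenerate is open. It contains $1/2$ if $\sigma=I$ and $b=-\nabla U$.
\end{Theorem}

\begin{Remark}
$\rhd$ For the quartic double well $b(x)=x-x^3$, Theorem~\ref{thm:main} applies to every $H$. When $H\ge1/2$ it covers the ordinary hitting time of $\cD$.

\noindent$\rhd$ As a check on \eqref{eq:K}, take $H=1/2$, $d=1$, $\sigma=1$, and $b(x)=x^2-1$ near $[a_-,z]=[-1,1]$. Then $x(t)=\tanh t$, $p=\dot v+v=2\cosh^{-2}t$, $2V=16/3$ and $\|\dot v\|^2=64/15$. The eigenvalues of $Q_v$ are $4/(n^2+n-2)$ for $n\ge2$, so that $\det'(I-Q_v)=1/5$. This gives $K=\pi$, which is the value of Kramers.

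\noindent$\rhd$ Two questions are left open. We do not know whether degenerate instantons actually occur, that is, whether $\alpha$ and $m$ are ever needed. We also do not treat the hitting time of $\cD$ when $\ell=0$ is not admissible.
\end{Remark}

\section{On the controlled equation}\label{sec:det}

\subsection{Outline of the proof of Theorems~\ref{thm:main} and~\ref{thm:EK}}

By Proposition~\ref{prop:conc}, up to times of order $e^{V/\eps^2}$, the input $\eps Z$ is close on each window of polynomial length to an element of $\cH$ of cost at most $V+\eps$. We then show that:
\begin{enumerate}
\item[(1)] such an input can cause a transition only if it is close to an instanton (Lemma~\ref{lem:compact});
\item[(2)] near an instanton, the outcome is decided by the sign of a smooth function $F$ that depends little on distant times (Lemma~\ref{lem:F});
\item[(3)] the probability that the input is near an instanton with $F>0$ is asymptotic to a finite-dimensional Laplace integral (Proposition~\ref{prop:laplace}).
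\end{enumerate}
Finite dependence then gives the exponential law, and conditioning on the past gives convergence of the mean.

\subsection{Part 1: small inputs}\label{sec:small}

By $\mathbf{(H_1)}$, for every sufficiently large $q$, solutions of \eqref{eq:ode} satisfy
\begin{equation}\label{eq:lyap}
\frac d{dt}|y|^2\le C-c|y|^2+C|w|^{2q}.
\end{equation}
So they exist for all later times, and they stay bounded if $w$ does.

\paragraph{Traps.} Near $a_\pm$ the field $b$ is strictly dissipative for a suitable scalar product. We can therefore fix small closed ellipsoids $\cE_\pm$ centred at $a_\pm$, and then $\eta>0$, with the following properties. As long as $|w|\le\eta$, the function $y$ cannot leave $\cE_\pm$, and two solutions with the same input whose $y$ lie in the same trap approach each other exponentially fast. If in addition $w\to0$, they converge to $a_\pm$. The closed $\eta$-neighbourhood of $\cE_+$ lies in $\cD$, and that of $\cE_-$ does not meet $\cD\cup\{z\}$.

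\paragraph{Cones.} Write vectors as $\zeta=(\zeta^u,\zeta^s)$ along the unstable and stable spaces of $Db(z)$. Use a Euclidean norm for which the stable block is strictly dissipative, and let $\zeta^u>0$ point along the branch that leads to $a_+$. Put $\cK_\pm=\{\pm\zeta^u>|\zeta^s|\}$. Let $\cS$ be a small closed ball centred at $z$ and disjoint from $\cD$.

The difference of two solutions in $\cS$ with the same input solves $\dot\zeta=\tilde A\zeta$, where $\tilde A(t)$ is close to $Db(z)$. For any such linear equation, the cones $\cK_\pm$ are forward invariant, $|\zeta^u|$ grows exponentially inside them, and a solution that never enters them decays. We also take $\cS$ so small that the backward orbits of $b$ that stay in $\cS$ form the local unstable manifold, and that $z$ is the only complete orbit in $\cS$.

\begin{Lemma}\label{lem:small}
\emph{(i)} There is $T_1$ such that the following holds for every small $\eta_1\in(0,\eta)$. Suppose that $|x(s)-z|\le\eta_1$, that $x$ first reaches $\partial\cS$ after $s$ at time $t$, and that $|w|\le\eta_1$ on $[s,t+T_1]$. Then $y(t+T_1)\in\cE_\pm$, where $\pm$ is the sign of $(x(t)-z)^u$. If this sign is negative, $x$ avoids $\cD$ on $[s,t+T_1]$.

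\emph{(ii)} Fix such an $\eta_1$. For each $M$ there are $T_M,\eta_M>0$ such that, if $|y(s)|\le M$ and $|w|\le\eta_M$ on $[s,s+T_M]$, then at some time of this interval $y\in\cE_-\cup\cE_+$ or $|x-z|\le\eta_1$.
\end{Lemma}

\begin{proof}
(i) Along any sequence with $\eta_1\to0$, a subsequence of the paths $x(t+\cdot)$ converges locally uniformly to an orbit of $b$ that lies on $\partial\cS$ at time $0$. We have $t-s\to\infty$, since otherwise this orbit would pass through $z$. The limit is therefore one of the two unstable branches. Choose $T_1$ so that at time $T_1$ each branch is in the interior of its trap. The branch leading to $a_-$ does not meet $\cD$.

(ii) Every orbit of $b$ enters the interior of a trap or comes within $\eta_1/2$ of $z$. Continuous dependence and compactness of the ball of radius $M$ give the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dest}]
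Near $-\infty$ we have $|w|\le\eta$. By contraction, there is exactly one solution with $y\in\cE_-$ near $-\infty$. It tends to $a_-$, and its value at a given time is continuous in $w\in C_0$. By \eqref{eq:lyap} and Lemma~\ref{lem:small}, it is eventually trapped or it eventually stays in $\cS$. In the second case the limits of its shifts are complete orbits in $\cS$, so it tends to $z$. Openness follows from continuity and trapping.
\end{proof}

We record two consequences, valid for $v\in\cH$:
\begin{equation}\label{eq:scaling}
\dest(v)\ne a_-\ \Longrightarrow\ \|v\|_\infty>\eta,\qquad\qquad
\dest(v)=a_+\ \Longrightarrow\ \tfrac12\|v\|^2>V .
\end{equation}
The first is trapping. For the second, openness and connectedness give $s\in(0,1)$ with $\dest(sv)=z$. The first implication shows that $V>0$. A smooth path from $a_-$ to $z$ that is constant outside $[0,1]$ has $f\in C_c^\infty$ in \eqref{eq:norm}, so $V<\infty$.

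\subsection{Part 2: inputs of cost at most $V$}

\begin{Lemma}\label{lem:bumps}
For all $M,r>0$ there is $N$ such that $\{t:|v(t)|\ge r\}$ is covered by $N$ unit intervals whenever $\|v\|\le M$.
\end{Lemma}

\begin{proof}
Let $t_1,\dots,t_n$ be points of this set at mutual distances at least $1$, and let $\nu_i=v(t_i)/|v(t_i)|$. Then
\[
nr\le\sum_i\langle\nu_i,v(t_i)\rangle\le M\,\mathrm{Var}\Big(\sum_i\langle\nu_i,Z_{t_i}\rangle\Big)^{1/2}.
\]
The covariance of $Z$ tends to $0$ at infinity, so the variance is $o(n^2)$ uniformly in the points. Hence $n$ is bounded.
\end{proof}

\begin{Lemma}\label{lem:compact}
Let $v_n\in\cH$ satisfy $\limsup\frac12\|v_n\|^2\le V$. Let $x_n$ be solutions on intervals $I_n=[s_n,t_n]$, with inputs $u_n$ such that $\sup_{I_n}|u_n-v_n|\to0$. Suppose that $y_n(s_n)\in\cE_-$, and that $|u_n|\le\eta$ on an initial part of $I_n$ whose length tends to infinity. Then, along a subsequence, one of the following holds.
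\begin{itemize}
\item[(a)] For some $c_n\in I_n$, the functions $\theta_{c_n}v_n$ converge in $\cH$ to an instanton.
\item[(b)] The set $\{t\in I_n:y_n(t)\notin\cE_-\text{ or }|u_n(t)|>\eta\}$ is covered by a bounded number of unit intervals. If $\ell$ is admissible and $n$ is large, $x_n$ does not stay in $\cD$ for a time $\ell$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $S_n=\{t\in I_n:|u_n(t)|>\eta\}$. By Lemma~\ref{lem:bumps}, after extraction there are a fixed number $N\geq0$ of points $c_n^1<\dots<c_n^N$ of $S_n$, with gaps tending to infinity, such that $S_n$ lies within a bounded distance of them. We have $c_n^1-s_n\to\infty$. We may assume that $\theta_{c_n^i}v_n$ converges weakly to some $v^i$, and then $\frac12\|v^i\|^2\le V$.

Up to a bounded time before $c_n^1$, the function $y_n$ stays in $\cE_-$. Every local uniform limit of $x_n(c_n^1+\cdot)$ is therefore a solution with input $v^1$ and with $y\in\cE_-$ near $-\infty$. So it equals $x[v^1]$ on its domain. If $\dest(v^1)=a_-$, then $y_n$ is back in $\cE_-$ a bounded time after this first cluster, unless $I_n$ has ended. It stays there until the second cluster, and the argument can be repeated.

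Suppose that $\dest(v^i)=a_-$ for all $i$. This gives the first assertion of (b). Visits to $\cD$ then occur within a bounded distance of the $c_n^i$. A stay of length $\ell$ would pass to one of the limits $x[v^i]$, which admissibility excludes.

Otherwise $\dest(v^i)\ne a_-$ for some $i$. By \eqref{eq:scaling} and the definition of $V$, we get $v^i\in\cM$. Then $\|v_n\|\to\|v^i\|$, so the weak convergence is strong and (a) holds.
\end{proof}

Suppose in particular that $u_n\in C_0$, that $\|u_n-v_n\|_\infty\to0$ with $v_n$ as in the lemma, and that either $\dest(u_n)\neq a_-$ or $x[u_n]$ stays in $\cD$ for a time $n$. Taking $I_n$ long enough excludes (b). So suitable shifts of a subsequence of $(v_n)$ converge to an instanton.

\begin{proof}[Proof of Proposition~\ref{prop:inst}(i)]
Apply the last observation to a minimizing sequence: $\cM$ is not empty. Let $\cM_0=\{v\in\cM:\max_{[0,1]}|v|\ge\eta\}$. Its integer shifts cover $\cM$ by \eqref{eq:scaling}. A sequence in $\cM_0$ has a subsequence that converges in $\cH$ after shifts. These shifts are bounded because the limit is in $C_0$. Hence $\cM_0$, which is closed by the same argument, is compact.
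\end{proof}

\subsection{Part 3: the neighbourhood of an instanton}

\begin{Lemma}\label{lem:F}
Let $v\in\cM$. There are an open ball $\cU$ of $C_0$ centred at $v$, numbers $t_1,L_0$, and a smooth function $F:\cU\to\R$, analytic if $b$ is analytic, with the following properties.
\begin{itemize}
\item[(i)] For $j=1,2,3$ and $w\in\cU$, we have $|D^jF(w)[\omega_1,\dots,\omega_j]|\le C\prod_i\|\omega_i\|_*$.
\item[(ii)] For $w\in\cU$, $\dest(w)$ is $a_-$, $z$ or $a_+$ according as $F(w)$ is negative, zero or positive. If $F(w)\le0$, then $x[w]$ avoids $\cD$ outside $[-t_1,t_1]$.
\item[(iii)] Let $L\ge L_0$ and $\pm F(w)\ge1/L$. Every solution on $[-L,L]$ with input $w$ and $y(-L)\in\cE_-$ satisfies $y(L)\in\cE_\pm$. If $F(w)<0$, it avoids $\cD$ outside $[-t_1,t_1]$.
\item[(iv)] We have $DF(v)=(v,\cdot)$ on $\cH$, and on $v^\perp$ the form $D^2F(v)$ is given by \eqref{eq:Q}.
\end{itemize}
\end{Lemma}

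\begin{proof}
\textbf{Step 1.} The matrix $A(t)=Db(x[v](t))$ has hyperbolic limits at $\pm\infty$, so $\dot\zeta=A\zeta$ has exponential dichotomies on both half-lines. The stable space on $\R_+$ has dimension $d-1$, and the unstable space on $\R_-$ is trivial. By \citet[Lemma~4.2]{palmer}, the operator $\frac d{dt}-A:C_b^1\to C_b$ is then Fredholm of index $-1$, and its range is the annihilator of the bounded solutions of $\dot p=-A^\top p$. The operator is injective, since no nonzero solution is bounded on $\R_-$. The bounded adjoint solutions thus form a line $\R p$, and they decay exponentially.

Choose $\varphi\in C_c^\infty$ with $\int\langle p,\varphi\rangle=1$. The map
\[
\cL(\zeta,f)=\dot\zeta-A\zeta+f\varphi
\]
is an isomorphism from $C_b^1\times\R$ onto $C_b$. For $w$ near $v$, the implicit function theorem gives $\bar y\in C_b^1$ near $x[v]-v$ and $F(w)$ near $0$ such that
\begin{equation}\label{eq:melnikov}
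\dot{\bar y}=b(\bar y+w)+w-F(w)\varphi .
\end{equation}
They are smooth in $w$, and analytic if $b$ is. Put $\bar x=\bar y+w$.

\textbf{Step 2.} Replacing $A$ by $Db(\bar x)$, and conjugating by the weight $\cosh\gamma t$ with $\gamma$ small, are small perturbations of $\cL$. Hence there is $\gamma_0>0$ such that the inverse of the linearization of \eqref{eq:melnikov} is bounded for the norms $\sup_te^{-\gamma|t|}|\zeta(t)|$, $0\le\gamma\le3\gamma_0$, uniformly for $w$ near $v$.

Differentiate \eqref{eq:melnikov} $j\le3$ times. The $j$th derivative of $(\bar y,F)$ solves this linearized equation. The right-hand side is a sum of pointwise products of the $\omega_i$ and of lower derivatives, with bounded coefficients. By induction, its norm with $\gamma=j\gamma_0$ is at most $C\prod_i\sup_te^{-\gamma_0|t|}|\omega_i(t)|$. This proves (i).

\textbf{Step 3.} Let $\zeta_0$ be the solution of $\dot\zeta_0=A\zeta_0+\varphi$ that vanishes near $-\infty$. It is unbounded, since $\int\langle p,\varphi\rangle\ne0$. So it eventually lies in one of the cones. Changing the signs of $p$ and $\varphi$ if needed, we may assume that this cone is $\cK_+$.

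Take $t_1$ so large that $\varphi$ is supported in $(-t_1,t_1)$ and $\zeta_0(t_1)\in\cK_+$. Increasing $t_1$ and then shrinking $\cU$, we obtain for all $w\in\cU$:
\[
|w|\le\eta_1\text{ outside }[-t_1,t_1],\qquad \bar y\in\cE_-\text{ before }-t_1,\qquad|\bar x-z|\le\eta_1/2\text{ after }t_1 .
\]
The difference $x[w]-\bar x$ vanishes before $-t_1$. On $[-t_1,t_1]$ it solves $\dot\zeta=\tilde A\zeta+F(w)\varphi$, with $\tilde A$ close to $A$. At time $t_1$ it therefore equals $F(w)\zeta_w$, where $\zeta_w$ is close to $\zeta_0(t_1)$. If $F(w)=0$, then $x[w]=\bar x$ stays in $\cS$ after $t_1$ and $\dest(w)=z$.

Now let $x$ be as in (iii). Contraction in $\cE_-$ gives
\[
x(t_1)-\bar x(t_1)=F(w)\zeta_w+O(e^{-cL}).
\]
For $L$ large and $\cU$ small, this vector lies in $\cK_\pm$ and its norm is between $c/L$ and $\eta_1/2$. So $x$ reaches $\partial\cS$ before time $t_1+C\log L$, with $x-\bar x\in\cK_\pm$. As $\eta_1$ is small compared with $\cS$, the sign of $(x-z)^u$ at that time is $\pm$. Lemma~\ref{lem:small}(i) and trapping give (iii). Applying (iii) to $x[w]$ with $L\to\infty$ completes (ii).

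\textbf{Step 4.} Differentiate \eqref{eq:melnikov} at $v$ and integrate against $p$. This gives
\[
DF(v)\omega=\int\langle p,(A+I)\omega\rangle=\int\langle p-\dot p,\omega\rangle .
\]
This functional is not zero on $C_c^\infty\subset\cH$, because $p$ is bounded and nonzero. Since $v$ minimizes the norm on $\{F=0\}$, we have $(v,\cdot)=\mu DF(v)$ for some $\mu\ne0$. For $s<1$ close to $1$ we have $\dest(sv)=a_-$, hence $F(sv)<0$. Thus $\mu>0$. Replacing $(p,\varphi,F)$ by $(\mu p,\varphi/\mu,\mu F)$ makes $\mu=1$.

If $\omega\in v^\perp$, then $DF(v)\omega=0$, and $\zeta=D\bar x(v)\omega$ is the bounded solution of the linearized equation. Differentiating \eqref{eq:melnikov} twice and integrating against $p$ gives \eqref{eq:Q}.
\end{proof}

By (i), $F$ is Lipschitz on $\cU$ for $\|\cdot\|_*$, and its first three derivatives extend continuously to $\cB$. We shall use the following standard fact \citep[see][]{bogachev}. Let $Y$ be a centred Gaussian element of $\cB$ and let $Q$ be a continuous quadratic form on $\cB$. The restriction of $Q$ to the Cameron--Martin space of $Y$ is of trace class, with trace norm at most $C\|Q\|\,\e\|Y\|_*^2$. If its eigenvalues are less than $1$, then
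\begin{equation}\label{eq:gaussdet}
\e\,e^{Q(Y)/2}=\det(I-Q)^{-1/2}.
\end{equation}
In particular $Q_v$ is of trace class. The second order condition for a constrained minimum gives $Q_v\le I$.

Let $e_1,\dots,e_k$ be an orthonormal basis of $\cN_v$. Let $P$ be the orthogonal projection of $\cH$ onto $\cN_v^\perp$, and let $\nabla F$ be the gradient of $F$ in $\cH$. Each functional $(e_i,\cdot)$ is a linear combination of $D^2F(v)[e_i,\cdot]$ and $DF(v)$, so it is continuous on $\cB$.

\begin{Lemma}\label{lem:reduce}
For $\beta\in\R^k$ near $0$ there are $g_\beta\in\cN_v^\perp$ and $\mu_\beta\in\R$, with $g_0=v$ and $\mu_0=1$, such that $v_\beta=\sum_i\beta_ie_i+g_\beta$ satisfies
\begin{equation}\label{eq:lagrange}
F(v_\beta)=0,\qquad g_\beta=\mu_\beta P\nabla F(v_\beta).
\end{equation}
They are smooth in $\beta$, and analytic if $b$ is. The function $\Phi(\beta)=\frac12\|v_\beta\|^2-V$ is nonnegative. The instantons close to $v$ in $\cH$ are exactly the $v_\beta$ with $\Phi(\beta)=0$.
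\end{Lemma}

\begin{proof}
The linearization of \eqref{eq:lagrange} in $(g,\mu)$ is
\[
(g,\mu)\mapsto\big(g-P\nabla^2F(v)g-\mu v,\ (v,g)\big),
\]
a compact perturbation of the identity of $\cN_v^\perp\times\R$. If $(g,\mu)$ is in its kernel, then $g\in v^\perp$ and $((I-Q_v)g,g)=0$. So $g\in\cN_v$, whence $g=0$ and $\mu=0$. The implicit function theorem applies. We have $\Phi\ge0$ because $\dest(v_\beta)=z$. An instanton near $v$ is a multiple of the gradient of $F$ at that point, with multiplier near $1$. It thus solves \eqref{eq:lagrange}, and local uniqueness concludes.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:inst}]
Only the assertion on $\dot v$ remains. For small $t$, the instanton $\theta_tv$ lies on the finite-dimensional manifold $\{v_\beta\}$. Functionals $\omega\mapsto\int\langle\phi,\omega\rangle$ with $\phi\in C_c^\infty$ separate points, so finitely many of them are local coordinates on this manifold. They are smooth along $t\mapsto\theta_tv$. Hence this curve is smooth in $\cH$, and $\dot v\in\cH\setminus\{0\}$. The norm and $F$ are constant along the curve. Differentiating gives $\dot v\in v^\perp$ and $((I-Q_v)\dot v,\dot v)=0$, so $\dot v\in\cN_v$.
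\end{proof}

\subsection{Proof of Proposition~\ref{prop:adm}}

Suppose that $\frac12\|v_n\|^2\le V$ and that $x[v_n]$ stays in $\cD$ for a time $n$. After shifts and extraction, $v_n$ converges to an instanton. By \eqref{eq:scaling}, $\dest(v_n)\ne a_+$. Lemma~\ref{lem:F}(ii) then confines the visits to $\cD$ to $[-t_1,t_1]$, a contradiction.

For the second assertion, suppose that $\frac12\|v\|^2\le V$ and $x[v](t_0)\in\cD$. Put $f=\dot v+v$. If $H=1/2$, replace $f$ by $f\one_{(-\infty,t_0]}$. The norm does not increase and the destination becomes $a_+$, which contradicts \eqref{eq:scaling}.

If $d=1$ and $H>1/2$, we may assume $a_-<z<a_+$. The forces $f$ arising from $\cH$ are the functions in $L^{1/(1-H)}$ with
\[
\iint|f(t)-f(s)|^2|t-s|^{-2H}ds\,dt<\infty,
\]
and $\|v\|^2$ is a constant multiple of this integral. Replacing $f$ by $\max(f,0)$ does not increase it. By comparison, the new path lies above $x[v]$, and after $t_0$ it lies above an orbit of $b$ that converges to $a_+$. This again contradicts \eqref{eq:scaling}.\qed

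\subsection{Proof of Theorem~\ref{thm:open}}

The map $\dest$ does not depend on $H$. The formula for $\hat\kappa$ shows that $\kappa$ is continuous in $H$ with values in $L^2$. So the operators $J_H:h\mapsto\sigma\kappa*h$, from $L^2$ to $C_0$, are continuous in $H$ for the operator norm.

Suppose that all instantons for $H$ are nondegenerate, and let $H_n\to H$. If $J_Hh$ is an instanton and $s>1$ is close to $1$, then $\dest(sJ_Hh)=a_+$ by Lemma~\ref{lem:F}. The same holds for $sJ_{H_n}h$ when $n$ is large. By \eqref{eq:scaling}, $\limsup V(H_n)\le V(H)$.

Let $u_n=J_{H_n}h_n$ be instantons for $H_n$, and apply Lemma~\ref{lem:compact} with $v_n=J_Hh_n$. After shifts and extraction, $h_n\to h$ in $L^2$, where $v=J_Hh$ is an instanton. Let $F$ be attached to $v$. Then $h_n=\mu_nJ_{H_n}^*DF(u_n)$ with $\mu_n\to1$. The computation of Step~4 above, made at $u_n$, identifies $Q_{u_n}$ with the compression of $\mu_nJ_{H_n}^*D^2F(u_n)J_{H_n}$ to $h_n^\perp$. These compact operators converge in norm to the one representing $Q_v$. For large $n$, the eigenvalue $1$ therefore has multiplicity at most one. This proves openness.

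Let $H=1/2$, $\sigma=I$ and $b=-\nabla U$. For a path from $a_-$ to $z$,
\[
\tfrac12\int|\dot x+\nabla U(x)|^2=\tfrac12\int|\dot x-\nabla U(x)|^2+2\big(U(z)-U(a_-)\big).
\]
So the optimal path is the reversed unstable branch, and $p=2\dot x$. An integration by parts gives
\[
((I-Q_v)\omega,\omega)=\int|\dot\zeta+\nabla^2U(x)\zeta|^2+2\int D^3U(x)[\dot x,\zeta,\zeta]=\int|\dot\zeta-\nabla^2U(x)\zeta|^2 .
\]
If this vanishes, $\zeta$ is a bounded solution of the adjoint equation, hence a multiple of $p$. Since $\omega\mapsto\zeta$ is injective, $\dim\cN_v=1$.\qed

\section{Proofs of the probabilistic results}\label{sec:prob}

\subsection{Proof of Proposition~\ref{prop:conc}}

The kernel satisfies $\dot\kappa=-\kappa+c_H(H-\frac12)t^{H-3/2}$ for $t>0$. By Gronwall's lemma,
\[
|\kappa(t)|+|\dot\kappa(t)|\le Ct^{H-3/2},\qquad t\ge1 .
\]
This is the linear case of the estimate on conditioned paths in \citet[Lemma~2]{bkpv}. It shows that the three normalized Gaussian processes in (i) have bounded variances, and increments of variance at most $C|s-s'|^{\min(2H,1)}$, uniformly in $R$ and $t$. Dudley's bound and Gaussian concentration give (i).

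We have $R\ge R^{1-H}\ge\eps^{-10}$. By (i) and a union bound, outside an event of probability at most $\exp(-\eps^{-3})$ we have $|Z-\tilde Z|\le\eps^5$ on $[-R^3,R^3]$, and $|Z_t|\le\eps^5|t|$ for $|t|\ge R/2$. These bounds imply $\|w_0-\eps Z\|_*\le\eps^4$.

Again by (i), the set $E=\{w:\sup_{[-R^3,R^3]}|w|\le\eps^{-1/2}\}$ satisfies $\p(Z\in E)\ge1/2$. For such a set, the inequality of \citet{borell} gives
\[
\p\big(Z\notin E+\{v\in\cH:\|v\|\le r\}\big)\le e^{-r^2/2}.
\]
Take $r^2=2(V+\eps)/\eps^2$.\qed

\subsection{The probability of a transition near an instanton}

We use the following consequence of resolution of singularities \citep[Chapter~7]{agv}.

\medskip
\noindent\textbf{(L)} \textit{Let $\Phi\ge0$ be real analytic near $0\in\R^k$, with $\Phi(0)=0$. There are a rational $\gamma\ge0$, an integer $m\ge0$ and a neighbourhood of $0$ on which the measures $\eps^{-\gamma}|\log\eps|^{-m}e^{-\Phi(\beta)/\eps^2}d\beta$ converge vaguely to a measure whose support contains $0$.}

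\medskip
\noindent This is usually stated for smooth test functions, and it extends to continuous ones by positivity. It is trivial if $\Phi\equiv0$.

Fix $v\in\cM$, with $\cU$ and $F$ as in Lemma~\ref{lem:F}. For $v'\in\cH$,
\begin{equation}\label{eq:weakstrong}
\|v'-v\|^2=\|v'\|^2-2V-2(v,v'-v)\le\|v'\|^2-2V+C\|v'-v\|_* .
\end{equation}
Let $\cO=\{w\in\cB:\|w-v\|_*<\rho\}$, where $\rho<\|v\|_*$. By \eqref{eq:weakstrong}, if $\rho$ is small then
\begin{equation}\label{eq:star}
\tfrac12\|v'\|^2\le V+\rho\ \text{ and }\ \|v'-v\|_*\le3\rho\quad\Longrightarrow\quad\|v'-v\|_\infty\le\tfrac12\,\mathrm{radius}(\cU).
\end{equation}

\begin{Proposition}\label{prop:laplace}
Suppose that $b$ is analytic or that $v$ is nondegenerate, and let $\rho$ be small. There are a rational $\alpha\ge0$, an integer $m\ge0$, and a finite measure $\varpi$ on $\cM$ whose support contains $v$, with the following property. Put $\lambda_\eps=\eps^{-\alpha}|\log\eps|^me^{-V/\eps^2}$. For every Lipschitz function $\psi\ge0$ on $\cB$ that vanishes outside $\cO$,
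\begin{equation}\label{eq:local}
\e\big[\psi(w_0)\one_{\dest(w_0)=a_+}\big]=(\varpi(\psi)+o(1))\lambda_\eps .
\end{equation}
Moreover,
\begin{equation}\label{eq:local2}
\begin{split}
\p\big(w_0\in\cO,\ \dest(w_0)=a_+\big)&=O(\lambda_\eps),\\
\p\big(w_0\in\cO\cap\cU,\ |F(w_0)|\le\eps^3\big)&=o(\lambda_\eps).
\end{split}
\end{equation}
If $v$ is nondegenerate, then $\alpha=m=0$ and $\cM\cap\cO$ is contained in a short arc of the curve $t\mapsto\theta_tv$. In this case $\varpi$ has a continuous density in $t$, whose value at $t=0$ is
\begin{equation}\label{eq:density}
\frac{\|\dot v\|}{2\pi\sqrt{2V\det'(I-Q_v)}} .
\end{equation}
\end{Proposition}

\begin{proof}
In Steps 1 to 3 the constants do not depend on $\rho$.

\textbf{Step 1.} We work on the event $G\cap\{\|\eps Z-v\|_*\le2\rho\}$, with $G$ given by Proposition~\ref{prop:conc}. Apply \eqref{eq:star} to the element of $\cH$ that approximates $\eps Z$. This shows that $w_0\in\cU$ for small $\eps$. Hence $\dest(w_0)=a_+$ if and only if $F(w_0)>0$. Put
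\[
\beta_i=(e_i,\eps Z),\qquad\omega=\eps Z-v_\beta,\qquad Q^\beta(\omega)=\mu_\beta D^2F(v_\beta)[\omega,\omega].
\]
Then $|\beta|+\|\omega\|_*\le C\rho$, and $(e_i,\omega)=0$ for all $i$. By \eqref{eq:lagrange}, the functional $(g_\beta,\cdot)$ is continuous on $\cB$, and Taylor's formula gives
\[
\mu_\beta F(w_0)=(g_\beta,\omega)+\tfrac12Q^\beta(\omega)+O(\|\omega\|_*^3+\eps^4).
\]
Therefore $E_-\Rightarrow F(w_0)>\eps^3$ and $F(w_0)\ge-\eps^3\Rightarrow E_+$, where
\[
E_\pm=\big\{(g_\beta,\omega)+\tfrac12Q^\beta(\omega)>\mp C(\|\omega\|_*^3+\eps^3)\big\}.
\]
We shall prove that, for both signs,
\begin{equation}\label{eq:goal}
\e[\psi(\eps Z)\one_{E_\pm}]=(\varpi(\psi)+o(1))\lambda_\eps
\end{equation}
whenever $\psi\ge0$ is Lipschitz and vanishes outside $\{\|w-v\|_*\le2\rho\}$. Since $\p(G^c)=o(\lambda_\eps)$, taking $\psi=1$ on the ball of radius $3\rho/2$ gives \eqref{eq:local2}. It also shows that replacing $\psi(w_0)$ by $\psi(\eps Z)$ in \eqref{eq:local} costs $o(\lambda_\eps)$. So \eqref{eq:local} follows as well.

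\textbf{Step 2.} The vector $\beta/\eps$ is standard normal and independent of $Z-\sum_i(e_i,Z)e_i$. Fix $\beta$, and write $g=g_\beta$ and $\hat g=g/\|g\|$. We have
\[
Z-\sum_i(e_i,Z)e_i=N\hat g+Y_\beta,
\]
where $N$ is standard normal and independent of $Y_\beta$. The variable $Y_\beta$ is the image of $Z$ under a bounded projection of $\cB$ that depends continuously on $\beta$. Its Cameron--Martin space is $(\cN_v\oplus\R g)^\perp$.

Substitute $\eps N=\|g\|+\eps^2s$, so that $\omega=\eps^2s\hat g+\eps Y_\beta$. Since $|\beta|^2+\|g\|^2=2V+2\Phi(\beta)$, we obtain
\begin{equation}\label{eq:exact}
\e[\psi(\eps Z)\one_{E_\pm}]=\frac{\eps^{1-k}e^{-V/\eps^2}}{(2\pi)^{(k+1)/2}}\int_{|\beta|\le C\rho}e^{-\Phi(\beta)/\eps^2}\,\Gamma_\eps(\beta)\,d\beta,
\end{equation}
where
\[
\Gamma_\eps(\beta)=\e\int_\R e^{-\|g\|s-\eps^2s^2/2}\,\psi(v_\beta+\omega)\one_{E_\pm}\,ds .
\]

\textbf{Step 3.} Where the last integrand is nonzero, $\|\omega\|_*\le C\rho$. Hence $\eps^2|s|=|(\hat g,\omega)|\le C\rho$ and $\eps\|Y_\beta\|_*\le C\rho$. Dividing the inequality that defines $E_+$ by $\eps^2$, we find
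\[
\|g\|s\ge-\tfrac12Q^\beta(Y_\beta)-C\rho|s|-C\rho\|Y_\beta\|_*^2-C .
\]
This bounds $s$ from below, and the integral in $s$ is at most
\[
C+C\exp\Big((1+C\rho)\big(\tfrac12Q^\beta(Y_\beta)+C\rho\|Y_\beta\|_*^2\big)\Big).
\]
On the Cameron--Martin space of $Y_\beta$, the eigenvalues of $Q^\beta$ are at most $1-c$. This holds at $\beta=0$ by the definition of $\cN_v$, and nearby by continuity. By \eqref{eq:gaussdet}, H\"older's inequality and Fernique's theorem, the displayed bound is bounded in $L^{r}$ for some $r>1$, uniformly in $\beta$, once $\rho$ is small.

Let $\eps\to0$, allowing $\beta$ to vary along a convergent sequence. For almost every $s$, the integrand tends to $e^{-\|g\|s}\psi(v_\beta)\one_{\|g\|s>-Q^\beta(Y_\beta)/2}$. By dominated convergence in $s$ and uniform integrability,
\[
\Gamma_\eps(\beta)\longrightarrow\psi(v_\beta)\Gamma_0(\beta)\quad\text{uniformly in }\beta,\qquad
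\Gamma_0(\beta)=\|g_\beta\|^{-1}\,\e\,e^{Q^\beta(Y_\beta)/2}.
\]
The function $\Gamma_0$ is continuous and positive.

\textbf{Step 4.} If $b$ is analytic, \eqref{eq:exact} and \textbf{(L)} give \eqref{eq:goal}, with $\alpha=k-1-\gamma$. The limit measure is carried by $\{\Phi=0\}$, so $\varpi$ is carried by $\cM$. The function $\Phi\ge0$ vanishes on the regular curve $t\mapsto((e_i,\theta_tv))_{i\le k}$, so it is at most $C$ times the squared distance to this curve. Hence $\int e^{-\Phi/\eps^2}d\beta\ge c\eps^{k-1}$, and $\alpha\ge0$.

If $v$ is nondegenerate, then $k=1$ and we can take $e_1=\dot v/\|\dot v\|$. The map $t\mapsto\beta=(e_1,\theta_tv)$ has derivative $\|\dot v\|$ at $0$. So every $v_\beta$ is a shift of $v$, and $\Phi\equiv0$. By \eqref{eq:weakstrong} and Lemma~\ref{lem:reduce}, this arc contains $\cM\cap\cO$. Now \eqref{eq:exact} gives \eqref{eq:goal} with $\alpha=m=0$, and $\varpi$ is the image of $(2\pi)^{-1}\Gamma_0(\beta)d\beta$. By \eqref{eq:gaussdet}, $\Gamma_0(0)=(2V\det'(I-Q_v))^{-1/2}$. This proves \eqref{eq:density}.
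\end{proof}

\subsection{Counting the transitions}

We now work under the assumptions of Theorem~\ref{thm:main}. Cover $\cM_0$ by finitely many balls $\cO_i$ given by Proposition~\ref{prop:laplace}, with associated $\cU_i$ and $F_i$. Let $\cO_*$ be their union, and let $r_0>0$ be its distance to $0$ in $\cB$.

As $|t|\to\infty$, $\|\theta_tv\|_*\to0$ uniformly in $v\in\cM_0$. Hence there is an integer $S$ such that
\begin{equation}\label{eq:S}
\|\theta_jv\|_*\le r_0/2\qquad\text{for all }v\in\cM\cap\overline{\cO_*}\text{ and }|j|>S .
\end{equation}
Let $\psi_i$ be the distance in $\cB$ to the complement of $\cO_i$. Put $\bar\psi=\sum_i\psi_i$ and $c_0=\min_{\cM_0}\bar\psi>0$, and define
\[
\Psi=\frac{\bar\psi}{\max\big(c_0,\ \sum_{|j|\le S}\bar\psi\circ\theta_j\big)} .
\]
This function is Lipschitz, takes values in $[0,1]$, and is positive exactly on $\cO_*$. By \eqref{eq:S},
\begin{equation}\label{eq:partition}
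\sum_{j\in\Z}\Psi(\theta_jv)=1,\qquad v\in\cM .
\end{equation}
Transitions will be counted by the stationary sequence
\[
\xi_j=\Psi(w_j)\one_{\dest(w_j)=a_+},\qquad\text{with mean}\quad\Lambda_\eps=\e\xi_0 .
\]

Call $j$ \emph{ambiguous} if $w_j\in\cO_i\cap\cU_i$ and $|F_i(w_j)|\le\eps^3$ for some $i$. The function $\Psi$ is a sum of Lipschitz functions, the $i$th of which vanishes outside $\cO_i$ and is positive at its centre. Apply Proposition~\ref{prop:laplace} to each of them and keep the terms of largest order. For some $K\in(0,\infty)$ and $\alpha,m$ as in Theorem~\ref{thm:main}, we get
\begin{equation}\label{eq:Lambda}
\begin{gathered}
\Lambda_\eps\sim K^{-1}\eps^{-\alpha}|\log\eps|^me^{-V/\eps^2},\\
\p(\xi_0>0)=O(\Lambda_\eps),\qquad\p(0\text{ is ambiguous})=o(\Lambda_\eps).
\end{gathered}
\end{equation}

An integer $s$ is \emph{regular} if the following hold on $I_s=[s-2R,s+5R^2]$:
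\begin{itemize}
\item[(R1)] $|\eps\tilde Z-v|\le2\sqrt\eps$ for some $v\in\cH$ with $\frac12\|v\|^2\le V+\eps$;
\item[(R2)] no integer is ambiguous;
\item[(R3)] $|Z-\tilde Z|\le\eps^4$.
\end{itemize}
The first two conditions involve $\tilde Z$ only. By Proposition~\ref{prop:conc} and \eqref{eq:Lambda}, for every fixed $M$,
\begin{equation}\label{eq:regular}
\p\big(\text{all integers in }[0,M/\Lambda_\eps]\text{ are regular}\big)\longrightarrow1 .
\end{equation}
The next two lemmas are deterministic statements about individual outcomes.

\begin{Lemma}\label{lem:cluster}
Let $\eps_n\to0$. Consider outcomes for which $0$ is regular, with $v_n$ given by \emph{(R1)}, and for which $\xi_j>0$ for some $j=j_n\in[0,4R^2]$. Along a subsequence, $\theta_jv_n$ converges in $\cH$ to an instanton, and for large $n$:
\begin{itemize}
\item[(i)] $\Psi(w_l)=0$ for $l\in[0,4R^2]$ with $|l-j|>S$;
\item[(ii)] $\xi_l=\Psi(w_l)$ for $|l-j|\le S$, and $\sum_{|l-j|\le S}\xi_l=1+o(1)$.
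\end{itemize}
\end{Lemma}

\begin{proof}
After extraction, $w_j\in\cO_i$ for a fixed $i$, and $\theta_jv_n$ converges weakly to some $v$ with $\frac12\|v\|^2\le V$. Then $w_j\to v$ in $\cB$. By \eqref{eq:star}, both $w_j$ and $v$ lie in $\cU_i$. We have $F_i(w_j)>0$, hence $F_i(v)\ge0$ and $\dest(v)\ne a_-$. By \eqref{eq:scaling}, $v\in\cM$. The norms converge, so the convergence holds in $\cH$ and therefore uniformly.

It follows that $\|w_l-\chi\theta_{l-j}v\|_\infty\to0$, uniformly in $l\in[-S,4R^2+S]$. With \eqref{eq:S}, this gives (i).

Let $|l-j|\le S$. The function $\theta_{j-l}w_l$ converges uniformly to $v$ and equals $w_j$ on $[-R/2+S,R/2-S]$. By Lemma~\ref{lem:F}(i) and (R2),
\[
F_i(\theta_{j-l}w_l)\ge F_i(w_j)-C/R\ge\eps^3-C/R>0 .
\]
Since $\dest$ is invariant under shifts, $\dest(w_l)=a_+$. Now (ii) follows from \eqref{eq:partition}.
\end{proof}

Put $y_t=X_t-\eps Z_t$. An integer $s\ge0$ is \emph{quiet} if $y_s\in\cE_-$ and $|\eps Z|\le\eta$ on $[s,s+R]$.

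\begin{Lemma}\label{lem:path}
For small $\eps$, if $s$ is regular and quiet, one of the following holds.
\begin{itemize}
\item[(A)] On $[s,s+3R^2]$, all $\xi_j$ vanish and $X$ does not stay in $\cD$ for a time $\ell$. Moreover, there is a quiet integer in $[s+R^2,s+2R^2]$.
\item[(B)] We have $\xi_j>0$ for some $j\in[s,s+4R^2]$, and $\tau_\eps\le s+5R^2$.
\end{itemize}
\end{Lemma}

\begin{proof}
Suppose that there are counterexamples with $\eps_n\to0$. Shift time so that $s=0$, and let $v_n$ be given by (R1). Then $\eps Z-v_n\to0$ uniformly on $I_0$.

$\rhd$ First case: no subsequence of $\theta_{c_n}v_n$, with $c_n\in[0,3R^2]$, converges to an instanton. By Lemma~\ref{lem:cluster}, the $\xi_j$ vanish on $[0,3R^2]$ for large $n$. Lemma~\ref{lem:compact}(b) holds on this interval along a subsequence. It excludes a stay in $\cD$, and it leaves only $O(R)$ integers of $[R^2,2R^2]$ that are not quiet. So (A) holds.

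$\rhd$ Second case: such a subsequence exists. By \eqref{eq:partition}, after a further extraction we can move $c_n$ by a bounded amount to an integer $j$ such that $\theta_jv_n\to v\in\cM\cap\cO_i$ for some $i$. Since $0$ is quiet and $\|v\|_\infty>\eta$, we have $j\ge R-O(1)$. On $I_0\setminus[j-R/2,j+R/2]$ the input $\eps Z$ tends to $0$ uniformly. In particular $y_{j-R/2}\in\cE_-$.

Let $w=\eps\chi\theta_jZ$. Both $w$ and $w_j$ converge uniformly to $v\in\cU_i$, and $\Psi(w_j)>0$. By (R2) and (R3), $F_i(w)$ has the sign of $F_i(w_j)$, and $|F_i(w)|\ge\eps^3/2\ge2/R$. We can thus apply Lemma~\ref{lem:F}(iii) to $X_{j+\cdot}$ with $L=R/2$.

If the sign is positive, then $\xi_j>0$ and $y_{j+R/2}\in\cE_+$. So $X$ stays in $\cD$ on $[j+R/2,5R^2]$, and (B) holds.

If the sign is negative, then $\xi_j=0<\Psi(w_j)$. By Lemma~\ref{lem:cluster}, no $\xi_l$ with $l\in[0,3R^2]$ can then be positive. Also $y\in\cE_-$ on $[0,5R^2]\setminus[j-R/2,j+R/2]$, which provides a quiet integer in $[R^2,2R^2]$. Finally, $X_{j+\cdot}$ can visit $\cD$ only on $[-t_1,t_1]$, where it converges uniformly to $x[v]$. Admissibility excludes a stay of length $\ell$. So (A) holds.

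In each case we have reached a contradiction.
\end{proof}

Let $s$ be quiet and put $J(s)=\min\{j\ge s:\xi_j>0\}$. Suppose that all integers in $[s,J(s)]$ are regular. Iterating Lemma~\ref{lem:path} until (B) occurs gives
\begin{equation}\label{eq:tauJ}
\tau_\eps\le J(s)+5R^2,\qquad\text{and}\qquad\tau_\eps\ge J(s)-4R^2\ \text{ if }\ \tau_\eps>s .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Step 1.} We show that $N_\eps=\sum_{0\le j<R^2}\xi_j$ satisfies
\begin{equation}\label{eq:block}
\p(N_\eps>0)\sim R^2\Lambda_\eps .
\end{equation}
Let $E$ be the event that $0$ is regular and that $\xi_j=0$ within distance $S+1$ of $0$ and of $R^2$. By \eqref{eq:Lambda} and Proposition~\ref{prop:conc}, $\p(E^c)=o(R^2\Lambda_\eps)$. On $E$, Lemma~\ref{lem:cluster} shows that $N_\eps$ is either $0$ or $1+o(1)$, uniformly in the outcome.

Under (R1) alone, $\xi_j>0$ implies $\|w_j\|_*\ge r_0$, and hence $|v|\ge r_0/2$ somewhere within a bounded distance of $j$. So $N_\eps\le C$ by Lemma~\ref{lem:bumps}. Therefore
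\[
\e[N_\eps\one_{E^c}]\le C\p(E^c)+R^2\p(G^c)=o(R^2\Lambda_\eps).
\]
Since $\e N_\eps=R^2\Lambda_\eps$, this proves \eqref{eq:block}.

\paragraph{Step 2.} Divide the integers from a deterministic $s$ onwards into blocks of length $R^2$, separated by gaps of length $4R$. The variables $\xi_j$ in different blocks are independent, and $R^2\Lambda_\eps\to0$. Fix $t>0$. By \eqref{eq:Lambda}, the probability that some $\xi_j$ is positive in a gap before $s+t/\Lambda_\eps$ is $O(1/R)$. Hence \eqref{eq:block} gives
\begin{equation}\label{eq:exp}
\p\big(J(s)-s>t/\Lambda_\eps\big)\longrightarrow e^{-t}.
\end{equation}

With probability tending to $1$, $|\eps Z|\le\sqrt\eps$ on $[0,2R]$. Then $X$ follows the orbit of $x_0$ into the trap without meeting $\cD$. So $R$ is quiet and $\tau_\eps>R$. By \eqref{eq:regular}, \eqref{eq:tauJ} and \eqref{eq:exp}, the variable $\Lambda_\eps\tau_\eps$ converges in law to an exponential variable of mean $1$. It remains to prove that it is uniformly integrable.

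\paragraph{Step 3.} We first control the past. Let $T=\lceil1/\Lambda_\eps\rceil$ and $n\ge1$, and put
\[
t_n=n^2T,\qquad s_n=t_n+nT,\qquad\Pi_t=\e[Z_t|\cF_{t_n}].
\]
Note that $s_n+2T\le t_{n+1}$. With $c$ and $q$ as in \eqref{eq:lyap}, let $\Omega_n\in\cF_{t_n}$ be the event that
\[
\sup_{[s_n,s_n+2T]}|\Pi|\le\eps^5\qquad\text{and}\qquad e^{-cs_n}|Z_0|^2+\int_0^{s_n}e^{-c(s_n-t)}|\Pi_t|^{2q}dt\le1 .
\]
By Proposition~\ref{prop:conc}(i), the first condition fails with probability at most $CT\exp(-c\eps^{10}(nT)^{2-2H})$. The left-hand side of the second has mean at most $C(nT)^{-2q(1-H)}$. Since $T$ is exponentially large, taking $q$ large gives
\begin{equation}\label{eq:past}
\p(\Omega_n^c)\le Cn^{-4}
\end{equation}
for all $n$ and all small $\eps$.

\paragraph{Step 4.} We show that, for small $\eps$ and all $n$,
\begin{equation}\label{eq:restart}
\p(\tau_\eps\le t_{n+1}\,|\,\cF_{t_n})\ge\tfrac12\qquad\text{on }\Omega_n .
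\end{equation}
In this step probabilities are conditional on $\cF_{t_n}$, and the estimates are uniform in $n$ and on $\Omega_n$.

The process $Z-\Pi$ is independent of $\cF_{t_n}$ and has bounded variance. By \eqref{eq:lyap}, the conditional mean of $|y_{s_n}|^2$ is bounded. Fix $M$ such that $|y_{s_n}|\le M$ with probability at least $9/10$.

After time $t_n+R$, the process $\tilde Z$ is independent of $\cF_{t_n}$, and $Z-\tilde Z$ is the sum of $\Pi$ and a centred Gaussian process independent of $\cF_{t_n}$. By Anderson's inequality and Proposition~\ref{prop:conc}(i), $|Z-\tilde Z|\le2\eps^5$ on $[s_n,s_n+2T]$ with probability $1-o(1)$. Put $s=s_n+2R$. With probability $1-o(1)$, all integers of $[s,s+T]$ are then regular, and $|\eps Z|\le\sqrt\eps$ on $[s_n,s+R]$. By \eqref{eq:exp}, $J(s)\le s+T$ with probability $1-e^{-1}+o(1)$.

On these events, Lemma~\ref{lem:small} leaves three possibilities. If $y_s\in\cE_+$, then $\tau_\eps\le s+R$. If $y_s\in\cE_-$, then $s$ is quiet, and \eqref{eq:tauJ} gives $\tau_\eps\le s_n+2T$. Otherwise $X$ stays in $\cS$ on $[s',s'+R]$, where $s'=s_n+T_M$. Since $9/10-e^{-1}>1/2$, it suffices to show that this last event has probability $o(1)$.

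Let $e_u$ be the unstable eigenvector of $Db(z)$. Let $\phi\ge0$ be a fixed nonzero smooth function supported in $(0,1)$, and put $e(t)=\phi(t-s')e_u$. Then $e=\sigma\kappa*h$, where $h\in L^2$ is a multiple of the left-sided fractional derivative of order $H-\frac12$ of $\sigma^{-1}(\dot e+e)$. In particular $h$ vanishes before $s'$. Hence $Z=Ne+Z'$, where $N$ is Gaussian with a fixed positive variance and is independent of $(Z',\cF_{t_n})$.

Fix $Z'$, and suppose that two values $N$ and $N'$ both keep $X$ in $\cS$ on $[s',s'+R]$. The two paths agree at time $s'$. The difference $\Delta$ of the corresponding functions $y$ solves
\[
\dot\Delta=\tilde A\Delta+\eps(N-N')(\tilde A+I)e,
\]
with $\tilde A$ close to $Db(z)$. Since $\cS$ was chosen small, $\Delta(s'+1)$ is $\eps(N-N')$ times a vector close to a fixed positive multiple of $e_u$. It therefore lies in one of the cones and then grows exponentially. This forces $|N-N'|\le C\eps^{-1}e^{-cR}$. So $N$ must lie in an interval of length $o(1)$, and \eqref{eq:restart} follows.

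\paragraph{Step 5.} By \eqref{eq:past} and \eqref{eq:restart},
\[
\p(\tau_\eps>t_{n+1})\le\tfrac12\p(\tau_\eps>t_n)+Cn^{-4}.
\]
Hence $\p(\tau_\eps>n^2T)\le Cn^{-4}$, and $\Lambda_\eps\tau_\eps$ is uniformly integrable. With Step~2, we get $\Lambda_\eps\e\tau_\eps\to1$, and the theorem follows from \eqref{eq:Lambda}. The definition of $\Lambda_\eps$ involves neither $x_0$ nor $\ell$, and the choices in Section~\ref{sec:det} can be made for two balls $\cD$ at once. So $K$, $\alpha$ and $m$ depend only on $b$, $\sigma$ and $H$.\qed

\subsection{Proof of Theorem~\ref{thm:EK}}

By Proposition~\ref{prop:laplace}, each $\cO_i$ meets a single orbit of instantons. So there are finitely many orbits, and $\alpha=m=0$. By \eqref{eq:local}, the measures $\varpi$ attached to two instantons agree where their balls overlap. The density of each of them at a point $\theta_tv$ can thus be computed in a ball centred at that point. It equals \eqref{eq:density}, which is invariant under shifts. Consequently,
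\[
e^{V/\eps^2}\Lambda_\eps\longrightarrow\sum_{i=1}^N\frac{\|\dot v_i\|}{2\pi\sqrt{2V\det'(I-Q_{v_i})}}\int_\R\Psi(\theta_tv_i)\,dt .
\]
Each integral equals $1$ by \eqref{eq:partition}. This is \eqref{eq:K}.\qed

\begin{thebibliography}{99}

\bibitem[Amorino et~al.(2024)]{anps} Amorino, C., Nualart, E., Panloup, F. and Sieber, J. (2024). Fast convergence rates for estimating the stationary density in SDEs driven by a fractional Brownian motion with semi-contractive drift. arXiv:2408.15904.

\bibitem[Arnold et~al.(1988)]{agv} Arnold, V.~I., Gusein-Zade, S.~M. and Varchenko, A.~N. (1988). \textit{Singularities of Differentiable Maps, Volume II}. Birkh\"auser.

\bibitem[Barbier-Chebbah et~al.(2024)]{barbier} Barbier-Chebbah, A., B\'enichou, O., Voituriez, R. and Gu\'erin, T. (2024). Long-term memory induced correction to Arrhenius law. \textit{Nat. Commun.} 15.

\bibitem[Ben~Arous(1988)]{benarous} Ben Arous, G. (1988). M\'ethodes de Laplace et de la phase stationnaire sur l'espace de Wiener. \textit{Stochastics} 25.

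\bibitem[Berglund(2013)]{berglund} Berglund, N. (2013). Kramers' law: validity, derivations and generalisations. \textit{Markov Process. Related Fields} 19.

\bibitem[Bertin et~al.(2020)]{bkpv} Bertin, K., Klutchnikoff, N., Panloup, F. and Varvenne, M. (2020). Adaptive estimation of the stationary density of a stochastic differential equation driven by a fractional Brownian motion. arXiv:2003.05167.

\bibitem[Bogachev(1998)]{bogachev} Bogachev, V.~I. (1998). \textit{Gaussian Measures}. American Mathematical Society.

\bibitem[Borell(1975)]{borell} Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. \textit{Invent. Math.} 30.

\bibitem[Bouchet and Reygner(2016)]{br} Bouchet, F. and Reygner, J. (2016). Generalisation of the Eyring--Kramers transition rate formula to irreversible diffusion processes. \textit{Ann. Henri Poincar\'e} 17.

\bibitem[Bovier et~al.(2004)]{begk} Bovier, A., Eckhoff, M., Gayrard, V. and Klein, M. (2004). Metastability in reversible diffusion processes I. \textit{J. Eur. Math. Soc.} 6.

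\bibitem[Budhiraja and Song(2020)]{bs} Budhiraja, A. and Song, X. (2020). Large deviation principles for stochastic dynamical systems with a fractional Brownian noise. arXiv preprint.

\bibitem[Day(1983)]{day} Day, M.~V. (1983). On the exponential exit law in the small parameter exit problem. \textit{Stochastics} 8.

\bibitem[Eichinger et~al.(2020)]{ekn} Eichinger, K., Kuehn, C. and Neam\c{t}u, A. (2020). Sample paths estimates for stochastic fast-slow systems driven by fractional Brownian motion. \textit{J. Stat. Phys.} 179.

\bibitem[Ellis and Rosen(1982)]{er} Ellis, R.~S. and Rosen, J.~S. (1982). Laplace's method for Gaussian integrals with an application to statistical mechanics. \textit{Ann. Probab.} 10.

\bibitem[Eyring(1935)]{eyring} Eyring, H. (1935). The activated complex in chemical reactions. \textit{J. Chem. Phys.} 3.

\bibitem[Freidlin and Wentzell(2012)]{fw} Freidlin, M.~I. and Wentzell, A.~D. (2012). \textit{Random Perturbations of Dynamical Systems}, third edition. Springer.

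\bibitem[Hairer(2005)]{hairer} Hairer, M. (2005). Ergodicity of stochastic differential equations driven by fractional Brownian motion. \textit{Ann. Probab.} 33.

\bibitem[Inahama(2013)]{inahama} Inahama, Y. (2013). Laplace approximation for rough differential equation driven by fractional Brownian motion. \textit{Ann. Probab.} 41.

\bibitem[Kramers(1940)]{kramers} Kramers, H.~A. (1940). Brownian motion in a field of force and the diffusion model of chemical reactions. \textit{Physica} 7.

\bibitem[Lee and Seo(2022)]{leeseo} Lee, J. and Seo, I. (2022). Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring--Kramers formula. \textit{Probab. Theory Related Fields} 182.

\bibitem[Lions(1984)]{lions} Lions, P.-L. (1984). The concentration-compactness principle in the calculus of variations. The locally compact case, part 1. \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1.

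\bibitem[Luckock and McKane(1990)]{lm} Luckock, H.~C. and McKane, A.~J. (1990). Path integrals and non-Markov processes III. \textit{Phys. Rev. A} 42.

\bibitem[Palmer(1984)]{palmer} Palmer, K.~J. (1984). Exponential dichotomies and transversal homoclinic points. \textit{J. Differential Equations} 55.

\bibitem[Pickands(1969)]{pickands} Pickands, J. (1969). Upcrossing probabilities for stationary Gaussian processes. \textit{Trans. Amer. Math. Soc.} 145.

\bibitem[Sliusarenko et~al.(2010)]{sliusarenko} Sliusarenko, O.~Yu., Gonchar, V.~Yu., Chechkin, A.~V., Sokolov, I.~M. and Metzler, R. (2010). Kramers-like escape driven by fractional Gaussian noise. \textit{Phys. Rev. E} 81.

\bibitem[Varvenne(2019)]{varvenne} Varvenne, M. (2019). Concentration inequalities for stochastic differential equations with additive fractional noise. \textit{Electron. J. Probab.} 24.

\bibitem[Zhu et~al.(2026)]{zjl} Zhu, Y., Jiang, X. and Li, Y. (2026). Persistence and long-time breakdown of most probable paths under time-dependent fractional noise with applications to KAM tori. arXiv:2609.11645.

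\end{thebibliography}

\end{document}
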